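\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{defin}{Definition}
\newtheorem{rem}{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\bo}{\mathfrak b}
\newcommand{\n}{\mathfrak n}
\newcommand{\s}{\mathfrak s}
\newcommand{\z}{\mathfrak z}
\newcommand{\hb}{\hat{\mathfrak b}}
\newcommand{\hn}{\hat{\mathfrak n}}
\newcommand{\B}{\mathcal B}
\newcommand{\Or}{\mathcal O}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\td}{\operatorname{trdeg}}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\eb}{\hfill q.e.d.\medskip}

\begin{document}

\title{Liouville integrability of characteristic Hamiltonian systems
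on all symplectic leaves of simple Poisson Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On every symplectic leaf of a simple Lie group with the standard
Poisson Lie structure, the characters extend to a Liouville
integrable system with rational integrals. The same holds for Toda
flows on every coadjoint orbit of a Borel subgroup. We also prove
degenerate integrability on every leaf of every factorizable Poisson
Lie group whose dual is algebraic.
\end{abstract}

\tableofcontents

\section{Introduction}

The spectral invariants of a Lax operator are integrals of motion.
For the open Toda chain there are exactly as many of them as the
Liouville theorem requires. Kostant \cite{Ko79} identified the phase
space of this chain with a small coadjoint orbit of a Borel subgroup,
and its integrals with the invariant polynomials of the simple Lie
algebra. On larger orbits the invariant polynomials still commute,
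but there are too few of them. Deift, Li, Nanda and Tomei \cite{DLNT}
found the missing integrals, which are rational functions, on generic
orbits for $\mathfrak{sl}_N$. Gekhtman and Shapiro \cite{GS} treated
generic orbits for all simple Lie algebras, and pointed out the
question of Liouville integrability on an arbitrary orbit.

Semenov-Tian-Shansky \cite{STS} extended this scheme to factorizable
Poisson Lie groups. The phase space is now a symplectic leaf in the
group, and the Hamiltonian is a conjugation invariant function.
Following \cite{R}, such systems are called characteristic. For the
standard structure on a simple group they are known to be Liouville
integrable on the leaves attached to pairs of Coxeter elements
\cite{HKKR} and on generic leaves in type $A$ \cite{Li}. Kogan and
Zelevinsky \cite{KZ} constructed Liouville integrable systems on
another family of leaves, but their Hamiltonians are twisted minors
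rather than characters.

For an arbitrary leaf of the standard structure, the main theorem of
Reshetikhin \cite{R} gives degenerate integrability in the sense of
Nekhoroshev \cite{N}: there are enough integrals, but they do not
commute. For smooth systems with compact invariant tori one can pass
from such integrals to commuting ones of class $C^\infty$ \cite{BJ}.
To do so without leaving the original class of functions is the
problem of Mishchenko and Fomenko, and the construction of \cite{BJ}
gives no algebraic integrals. For the nonstandard structures of
Belavin and Drinfeld, degenerate integrability on generic leaves is
listed as an expected result by Reshetikhin and Schrader \cite{RS}.

In this paper we prove that characteristic systems are Liouville
integrable, with rational integrals, on every symplectic leaf of a
simply connected complex simple Lie group with the standard Poisson
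Lie structure or any of its rational twists (Theorem \ref{main}). We
prove the same for Toda flows on every coadjoint orbit of a Borel
subgroup (Theorem \ref{toda}). We also extend the theorem of \cite{R}
to every leaf of every factorizable Poisson Lie group with algebraic
dual (Theorem \ref{deg}). An example in $SL_3$ shows that the
integrals cannot be taken polynomial on the group, and that the
rationality of the twist and the algebraicity of the dual cannot be
dropped (Proposition \ref{sharp}).

To prove Theorem \ref{main} we place a double Bruhat cell in the
boundary of a large cell of the loop group, show that the spectral
invariants form a complete commuting family on the large cell, and
carry this family to the boundary one divisor at a time. Factorization
coordinates on cells of loop groups, and integrability on affine
Coxeter cells, are due to Williams \cite{W}. Integrability of spectral
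invariants was proved by Fock and Marshakov \cite{FM} in affine type
$A$, and by Hurtubise and Markman \cite{HM} for elliptic systems of
any type. Our Proposition \ref{complete} is a statement of the same
kind, and we prove it directly. Limits of commutative subalgebras go
back to Vinberg \cite{Vi}. Lowest degree terms were used by Li, Li and
Lu \cite{LLL} to produce integrable systems for linearized Poisson
structures.

\section{Characteristic systems on factorizable Poisson Lie groups}

\subsection{The Poisson structure and its leaves}

Let $G$ be a connected complex linear algebraic group with Lie algebra
$\g$. Let $r\in\g\otimes\g$ be a solution of the classical
Yang--Baxter equation such that $r+r^{21}$ is invariant and
nondegenerate. The tensor $r+r^{21}$ defines an invariant form
$(\ ,\ )$, which we use to identify $\g$ with its dual. We regard
$a\otimes b$ as the operator $\phi\mapsto (b,\phi)a$ and put
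$a\wedge b=a\otimes b-b\otimes a$. Let $R$ be the operator
corresponding to $r$. Tangent bundles of groups are trivialized by
right translations. The factorizable Poisson Lie structure on $G$ is
\begin{equation}\label{pi}
\pi_g=R-\Ad_g R\,\Ad_g^{-1}.
\end{equation}

The dual Lie algebra is the subalgebra
$\g^*=\{(R\phi,(R-1)\phi)\mid\phi\in\g\}$ of $\g\oplus\g$. We say that
the dual is \emph{algebraic} if $\g^*$ is the Lie algebra of a
connected algebraic subgroup $G^*\subset G\times G$. This holds for
all Belavin--Drinfeld structures whose Cartan parameter is rational.
The symplectic leaves are the connected components of the
intersections of the diagonal $G\subset G\times G$ with double cosets
of $G^*$ \cite{STS,Y}. Thus, when the dual is algebraic, they are
smooth irreducible locally closed subvarieties.

\subsection{Two notions of integrability}

Let $X$ be an irreducible Poisson variety and let $F\supset\C$ be a
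subfield of $\C(X)$. At a general point the differentials of elements
of $F$ span a subspace $dF$ of dimension $\td F$. We write $\ker dF$
for its annihilator in the tangent space. If $\{F,F\}=0$, then $dF$ is
isotropic, and so
\[
\td F\le b(X):=\dim X-\tfrac12\rk\pi .
\]
We call $F$ \emph{complete} if $\{F,F\}=0$ and $\td F=b(X)$. This says
that $dF$ is a maximal isotropic subspace or, equivalently, that
\begin{equation}\label{crit}
\ker dF=\pi(dF)\quad\mbox{at a general point.}
\end{equation}

\begin{defin}
Let $A$ be a set of regular functions on a symplectic variety $S$.
It is \emph{Liouville integrable} if it lies in a complete subfield of
$\C(S)$. It is \emph{degenerately integrable} if there are Poisson
subfields $I\subset J\subset\C(S)$ such that $A\subset I$,
$\{I,J\}=0$ and $\td I+\td J=\dim S$.
\end{defin}

Liouville integrability is the special case $I=J$.

\subsection{Degenerate integrability}

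\begin{theorem}\label{deg}
Let $G$ be a factorizable Poisson Lie group with algebraic dual. On
every symplectic leaf $S\subset G$ the algebra of conjugation
invariant regular functions on $G$ is degenerately integrable.
\end{theorem}

\pf We use the theorem of Rosenlicht \cite{Ro}: if an algebraic group
acts on an irreducible complex variety, then on a dense invariant open
subset the tangent spaces to the orbits are the common kernels of the
differentials of the invariant rational functions.

Apply it to the closure of $\Ad_G(S)$ in $G$, and to the closure of
$\Ad_{G^*}(S)$ in $G\times G$, where $S$ is embedded diagonally. In
both cases every nonempty invariant open subset meets $S$, so
invariant rational functions can be restricted to $S$. Denote the two
resulting subfields of $\C(S)$ by $I$ and $J_0$. The field $I$
contains the restrictions of all class functions.

Let $g\in S$ be a general point, and put $\z=\ker(1-\Ad_g)$ and
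$E=\pi_g(\z)\subset T_gS$. By (\ref{pi}), $E=(1-\Ad_g)R\,\z$. The
tangent space to the conjugacy class of $g$ is $(1-\Ad_g)\g=\z^\perp$.
Therefore
\[
\ker dI=T_gS\cap\z^\perp\supset E,\qquad dI=\z|_{T_gS}.
\]
It follows that the Hamiltonian vector fields of $I$ span $E$, that
$\td I=\dim E$, and that $\{I,I\}=0$.

The tangent space to the $\Ad_{G^*}$-orbit of $(g,g)$ consists of the
pairs
\[
\big((1-\Ad_g)R\phi,\ (1-\Ad_g)(R-1)\phi\big),\qquad \phi\in\g .
\]
Such a pair is diagonal exactly when $\phi\in\z$. Hence
$\ker dJ_0=E$, so $\{I,J_0\}=0$ and $\td J_0=\dim S-\dim E$.

Let $J$ be the field of all rational functions commuting with $I$. It
is a Poisson subfield containing $I$ and $J_0$. Its differentials
vanish on $E$, so $\td J=\td J_0$. \eb

For the standard structure, the use of conjugation by $G^*$ in the
double is the idea of \cite{R}. The proof above shows that no
description of the leaves or of the quotient is needed.

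\section{Limits of complete fields}

Let $X$ be an irreducible variety and let $F$ be a subfield of
$\C(X)(t)$. The values at $t=0$ of those elements of $F$ which have no
pole there form a subfield $\overline F\subset\C(X)$.

\begin{lemma}\label{limit}
Let $(X,\pi)$ be a Poisson variety whose field $Z$ of rational Casimir
functions has transcendence degree $\dim X-\rk\pi$. Suppose that
$X'=X\times\C$ has a Poisson structure of the form
\[
\pi'=\pi+\xi\wedge t\partial_t ,
\]
where $\xi$ is a vector field on $X$. If $F\subset\C(X')$ is complete,
then the subfield of $\C(X)$ generated by $\overline F$ and $Z$ is
complete.
\end{lemma}

\pf If $f_1,f_2$ have no pole at $t=0$, then the value of
$\{f_1,f_2\}'$ at $t=0$ is $\{\bar f_1,\bar f_2\}$. So the field
$\overline FZ$ is Poisson commutative, and it remains to show that
$\td\overline FZ\ge b(X)$.

First we prove a case of Abhyankar's inequality:
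\begin{equation}\label{abh}
\td\overline F\ge\td F-1 .
\end{equation}
Let $y_1,\dots,y_q$ be a transcendence basis of $\C(X)$ over
$\overline F$. Suppose that the $y_i$ satisfy a nontrivial polynomial
relation over $F$. Dividing by a coefficient of least order in $t$ and
setting $t=0$, we get a nontrivial relation over $\overline F$, which
is impossible. Hence $\td F+q\le\dim X+1$, and this is (\ref{abh}).

1. Assume that $\xi(Z)=0$. Since $dZ=\ker\pi$, the vector $\xi$ lies
in the image of $\pi$ at a general point. Then $\rk\pi'=\rk\pi$ and
$b(X')=b(X)+1$, so (\ref{abh}) gives the claim.

2. Assume that $\xi(c)\ne0$ for some $c\in Z$. Then
$\rk\pi'=\rk\pi+2$ and $b(X')=b(X)$. If all nonzero elements of $F$
have order zero in $t$, then $F\cong\overline F$ and we are done.
Otherwise $F$ contains an element $p=p_0t^k+O(t^{k+1})$ with $k\ne0$
and $p_0\ne0$. For $f\in F$ without a pole at $t=0$, the coefficient
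of $t^k$ in the equation $\{f,p\}'=0$ is
\[
\{\bar f,p_0\}+kp_0\,\xi(\bar f)=0 .
\]
So the vector field $\{\,\cdot\,,p_0\}+kp_0\xi$ annihilates
$\overline F$. It sends $c$ to $kp_0\xi(c)\ne0$. Therefore $c$ is
transcendental over $\overline F$, and (\ref{abh}) gives
$\td\overline F(c)\ge\td F=b(X)$. \eb

\section{The standard structure and the loop group}

\subsection{Double Bruhat cells}

From now on $G$ is simple and simply connected, of rank $n$, and
$(\ ,\ )$ is a rational multiple of the Killing form. Fix opposite
Borel subgroups $B^\pm=HN^\pm$ with Lie algebras
$\bo_\pm=\h\oplus\n_\pm$. Let $W$ be the Weyl group, $w_0$ its longest
element, and $\h_\Q$ the rational span of the roots in $\h^*=\h$. For
$\sigma\in\wedge^2\h$ consider the $r$-matrix with
\begin{equation}\label{R}
R|_{\n_+}=1,\qquad R|_{\h}=\tfrac12+\sigma,\qquad R|_{\n_-}=0 .
\end{equation}
The standard structure is the case $\sigma=0$. We call $\sigma$ the
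twist and say that it is \emph{rational} if $\sigma\in\wedge^2\h_\Q$.
In that case the dual is algebraic.

The double Bruhat cell $G^{u,v}=B^+uB^+\cap B^-vB^-$ is smooth and
irreducible \cite{FZ}. The next lemma is well known for $\sigma=0$
\cite{HKKR,KZ}.

\begin{lemma}\label{meets}
Every symplectic leaf $S$ lies in one cell $G^{u,v}$. It meets every
nonempty Zariski open subset $U\subset G^{u,v}$ such that $HUH=U$.
\end{lemma}

\pf The tangent space of the cell through $g$ is
$(\bo_++\Ad_g\bo_+)\cap(\bo_-+\Ad_g\bo_-)$. It contains the image of
$\pi_g$, because $R\g\subset\bo_+$, $(R-1)\g\subset\bo_-$, and
(\ref{pi}) does not change when $R$ is replaced by $R-1$. This proves
the first claim.

Conversely, let $a=a_+-\Ad_ga'_+=a_--\Ad_ga'_-$ with
$a_\pm,a'_\pm\in\bo_\pm$. Put $\phi=a_+-a_-=\Ad_g(a'_+-a'_-)$. Then
$a-\pi_g\phi\in\h+\Ad_g\h$. So the multiplication map
$H\times S\times H\to G^{u,v}$ is a submersion. Its image meets $U$,
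and hence so does $S$. \eb

We will use the fundamental characters $\chi_1,\dots,\chi_n$, which
generate the algebra of class functions. Steinberg
\cite[Theorems 1.3 and 1.5]{St} proved that the non-regular elements
form a closed subset of codimension three in $G$, and that at a
regular element $g$ the differentials $d\chi_j$ are independent. Thus
at a regular element the gradients $\nabla\chi_j(g)\in\g$ form a basis
of $\ker(1-\Ad_g)$.

\subsection{Loops}

Let $LG=G(\C[z^{\pm1}])$ and $L\g=\g[z^{\pm1}]$. The space
$\g[[z^{\pm1}]]$ of all two-sided formal series is dual to $L\g$ under
the pairing $\langle a,\phi\rangle$ given by the constant term of
$(a(z),\phi(z))$. The group $LG$ acts on both spaces and preserves the
pairing. Put
\[
\hn_\pm=\n_\pm+z^{\pm1}\g[[z^{\pm1}]]_{\ge0},\qquad
\hb_\pm=\h\oplus\hn_\pm ,
\]
where the subscript means that $\hn_+$ consists of power series in $z$
and $\hn_-$ of power series in $z^{-1}$. The space of two-sided series
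is $\hn_+\oplus\h\oplus\hn_-$. Let $P$ be the operator equal to $1$,
$\frac12+\sigma$ and $0$ on these summands. For $\gamma\in LG$ define
\[
\Pi_\gamma=P-\Ad_\gamma P\,\Ad_\gamma^{-1}.
\]
This is the trigonometric $r$-matrix bivector. We need only the
following facts about it. It satisfies
\begin{equation}\label{cocycle}
\Pi_{\gamma\gamma'}=\Pi_\gamma+\Ad_\gamma\Pi_{\gamma'}\Ad_\gamma^{-1}.
\end{equation}
For a constant loop $g$ we have $\Pi_g\phi=\pi_g\phi_0$, where
$\phi_0$ is the constant term of $\phi$. In particular $\Pi_h=0$ for
$h\in H$. Finally,
\begin{equation}\label{lax}
\Pi_\gamma\phi=(1-\Ad_\gamma)P\phi\qquad\mbox{if }\Ad_\gamma\phi=\phi .
\end{equation}

Let $e_1^\pm,\dots,e_n^\pm$ be the Chevalley generators of $\g$. Put
$e_0^\pm=z^{\pm1}e_{\mp\theta}$, where $\theta$ is the highest root.

\begin{lemma}\label{elem}
Let $E=e_i^\pm$ with $0\le i\le n$, let $\beta\in\h$ be its weight
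under $H$, and put $\eta=(\sigma\pm\frac12)\beta$. Then
$\Pi_{\exp tE}=t\,\eta\wedge E$.
\end{lemma}

\pf Use the principal grading, in which $e_i^\pm$ has degree $\pm1$
and the part of degree zero is $\h$. The operator $[P,\ad E]$ vanishes
in all degrees except $0$ and $\mp1$. For $\phi\in\h$ we have
$[E,\phi]=-(\beta,\phi)E$, and since $\sigma$ is skew this gives
$[P,\ad E]\phi=-(\eta,\phi)E$. For $\phi$ of degree $\mp1$ we have
$[E,\phi]=\langle E,\phi\rangle\beta$, which gives
$[P,\ad E]\phi=\langle E,\phi\rangle\eta$. Thus
$[P,\ad E]=\eta\wedge E$. This tensor is invariant under $\exp tE$, so
$\frac{d}{dt}\Pi_{\exp tE}=\eta\wedge E$. \eb

Let $\B_+\subset G(\C[[z]])$ and $\B_-\subset G(\C[[z^{-1}]])$ be the
Iwahori subgroups, consisting of the series with constant term in
$B^+$ and in $B^-$ respectively. For each sign the double cosets of
$\B_\pm$ in $G(\C((z^{\pm1})))$ are indexed by the affine Weyl group,
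whose Coxeter generators are $s_0,\dots,s_n$ \cite{IM}. We write
$\dot w\in LG$ for a representative of $w$.

Let $\lambda$ be plus or minus the sum of the positive coroots. We
choose the sign so that the translation $\tau$ represented by
$z^\lambda$ moves the fundamental alcove into the antidominant
chamber. Then $\ell(s_i\tau)<\ell(\tau)$ for $i=1,\dots,n$. Hence
every reduced word of an element of $W$ can be continued to a reduced
word of $w_0$, and then to a reduced word of $\tau$.

\subsection{Factorization coordinates}

Fix $u,v\in W$. Given a sequence $E_1,\dots,E_m$ of generators
$e_i^\pm$, let $u_k$ be the product of the reflections $s_i$
corresponding to the letters $e_i^-$ among $E_1,\dots,E_k$. Define
$v_k$ in the same way from the letters $e_i^+$. We can choose the
sequence so that all these products are reduced and, for some
$p\le q\le m$,
\[
(u_p,v_p)=(u,v),\qquad (u_q,v_q)=(w_0,w_0),\qquad
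(u_m,v_m)=(\tau,\tau).
\]
Put $X_k=H\times(\C^\times)^k$ and define $\Phi_k:X_k\to LG$ by
\[
\Phi_k(h,t_1,\dots,t_k)=h\exp(t_1E_1)\cdots\exp(t_kE_k).
\]
For $k\le q$ the map $\Phi_k$ is an isomorphism onto a Zariski open
subset of $G^{u_k,v_k}$ \cite[Theorem 1.2]{FZ}. This subset is stable
under left and right multiplication by $H$.

Let $\beta_k,\eta_k\in\h$ be the elements attached to $E_k$ in Lemma
\ref{elem}, and let $\partial_\eta$ be the invariant vector field on
$H$ defined by $\eta\in\h$. Define bivectors $\pi_k$ on $X_k$ by
$\pi_0=0$ and
\begin{equation}\label{tower}
\pi_k=\pi_{k-1}+\xi_k\wedge t_k\partial_{t_k},\qquad
\xi_k=\partial_{\eta_k}-\sum_{j<k}(\beta_j,\eta_k)\,t_j\partial_{t_j}.
\end{equation}
They are translation invariant on the torus $X_k$, and hence Poisson.

\begin{lemma}\label{chart}
\begin{enumerate}
\item The differential of $\Phi_k$ takes $\pi_k$ to $\Pi_{\Phi_k}$.
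\item We have $\Phi_k=b_+\dot u_kb_+'=b_-\dot v_kb_-'$, where
$b_\pm,b'_\pm\in\B_\pm\cap LG$ depend regularly on the point of $X_k$.
\item The map $\Phi_k$ is injective.
\item For a general $x\in X_m$, the loop $\Phi_m(x)$ takes a regular
value at every $z\in\C^\times$.
\end{enumerate}
\end{lemma}

\pf We prove the first three parts by induction on $k$. Write
$\gamma=\Phi_{k-1}$, so that $\Phi_k=\gamma\exp(t_kE_k)$.

1. The field $\xi_k$ on $X_{k-1}$ corresponds to right multiplication
of $\gamma$ by $\exp(\varepsilon\eta_k)$. So $d\Phi_k$ takes $\xi_k$
to $\Ad_\gamma\eta_k$, and it takes $t_k\partial_{t_k}$ to
$t_k\Ad_\gamma E_k$. Now apply (\ref{cocycle}) and Lemma \ref{elem}.

2. Let $\gamma=b\,\dot u_{k-1}b'$. If $E_k=e_i^+$, the new factor is
absorbed into $b'$. If $E_k=e_i^-$, a computation in $SL_2$ gives
$\exp(t_kE_k)=b_1\dot s_ib_2$, with $b_1,b_2\in\B_+$ regular in
$t_k\in\C^\times$. Write $b'b_1=\exp(ce_i^+)b''$ with
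$\dot s_i^{-1}b''\dot s_i\in\B_+$. The number $c$ is a regular function
of $b'b_1$. Since $\ell(u_{k-1}s_i)>\ell(u_{k-1})$, conjugation by
$\dot u_{k-1}$ takes $\exp(ce_i^+)$ into $\B_+$. Moving this factor to
the left and $b''$ to the right gives the first decomposition. The
second is obtained in the same way.

3. Suppose that $\Phi_k(x,t)=\Phi_k(x',t')$ with $t\ne t'$. Then
$\Phi_{k-1}(x')=\Phi_k(x,t-t')$. This contradicts part 2, because
$(u_{k-1},v_{k-1})\ne(u_k,v_k)$. So $t=t'$, and then $x=x'$.

4. We have $\Phi_m=g\,y(z)$, where $g=\Phi_q$ runs over an open subset
of $G$ and $y$ depends only on $t_{q+1},\dots,t_m$. By Steinberg's
theorem, the pairs $(x,z)$ for which $g\,y(z)$ is not regular form a
subset of codimension at least three in $X_m\times\C^\times$. Its
projection to $X_m$ is not dense. \eb

\section{Liouville integrability of characteristic systems}

\subsection{Spectral invariants}

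The following lemma is proved in the Appendix.

\begin{lemma}\label{local}
Fix a sign. Let $\gamma\in\B_\pm z^\lambda\B_\pm$, and let
$\zeta\in\g((z^{\pm1}))$ satisfy
$(1-\Ad_\gamma)\zeta\in\hb_\pm+\Ad_\gamma\hb_\pm$. Then
$\zeta=\nu+\phi$, where $\nu\in\hn_\pm$, $\phi\in\g((z^{\pm1}))$ and
$\Ad_\gamma\phi=\phi$.
\end{lemma}

Let $F_m\subset\C(X_m)$ be the field generated by the coefficients of
the Laurent polynomials $\chi_j(\Phi_m(x)(z))$, $j=1,\dots,n$.

\begin{proposition}\label{complete}
The field $F_m$ is complete.
\end{proposition}

\pf Let $x\in X_m$ be a general point and put $\gamma=\Phi_m(x)$. An
injective morphism is an immersion at a general point, so we may
identify $T_xX_m$ with a subspace $V\subset L\g$. Every covector on
$V$ is the restriction of a two-sided series $\phi$. By Lemma
\ref{chart}(1), $\pi_m$ sends this covector to $\Pi_\gamma\phi\in V$.

Put $\nabla_j=\nabla\chi_j(\gamma(z))\in L\g$. The space $dF_m$
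consists of the restrictions of the series
\begin{equation}\label{cov}
\phi=\sum_{j=1}^n c_j(z)\nabla_j ,
\end{equation}
where the $c_j$ are two-sided scalar series. Also
\[
\ker dF_m=\{a\in V\mid (a(z),\nabla_j(z))=0\mbox{ for all }j
\mbox{ and all }z\}.
\]
We verify the two inclusions in (\ref{crit}).

A series (\ref{cov}) is fixed by $\Ad_\gamma$. By (\ref{lax}),
$\Pi_\gamma\phi$ lies in $(1-\Ad_\gamma)\g[[z]]$. This space is
orthogonal to every $\nabla_j$ over $\C((z))$. Hence
$\pi_m(dF_m)\subset\ker dF_m$.

Conversely, let $a\in\ker dF_m$. For each $z\in\C^\times$ the element
$\gamma(z)$ is regular, so the vectors $\nabla_j(z)$ span
$\ker(1-\Ad_{\gamma(z)})$. Therefore $a(z)$ lies in the image of
$1-\Ad_{\gamma(z)}$. This map has constant rank on the affine curve
$\C^\times$, so
\[
a=(1-\Ad_\gamma)\zeta\qquad\mbox{for some }\zeta\in L\g .
\]
Differentiating the decompositions in Lemma \ref{chart}(2), we get
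$a\in\hb_\pm+\Ad_\gamma\hb_\pm$ for both signs. By Lemma \ref{local},
\[
\zeta=\nu_++\phi_+=\nu_-+\phi_- ,
\]
where $\nu_\pm\in\hn_\pm$ and the series $\phi_\pm\in\g((z^{\pm1}))$
are fixed by $\Ad_\gamma$. The $\nabla_j$ form a basis of
$\ker(1-\Ad_\gamma)$ over $\C(z)$, and hence over both fields
$\C((z^{\pm1}))$. So the two-sided series
\[
\phi=\phi_--\phi_+=\nu_+-\nu_-
\]
has the form (\ref{cov}). Since $P\phi=\nu_+$, formula (\ref{lax})
gives
\[
\Pi_\gamma\phi=(1-\Ad_\gamma)\nu_+=(1-\Ad_\gamma)\zeta=a .
\]
Thus $a\in\pi_m(dF_m)$. \eb

\subsection{Integrability on an arbitrary leaf}

\begin{theorem}\label{main}
Let $G$ be a simply connected complex simple Lie group with the
standard Poisson Lie structure, or with the structure (\ref{R}) for a
rational twist $\sigma$. Let $S$ be any symplectic leaf of $G$, and
let $\dim S=2d$. Then the restrictions of $\chi_1,\dots,\chi_n$ to $S$
lie in a complete subfield of $\C(S)$.

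In particular, every maximal algebraically independent subset of
$\{\chi_j|_S\}$ extends to a set of $d$ independent Poisson commuting
rational functions on $S$, and these functions are integrals of every
characteristic system on $S$.
\end{theorem}

\pf Let $S\subset G^{u,v}$, and use the tori $X_k$ constructed for
this pair $(u,v)$. Since $\sigma$ is rational, each $\pi_k$ has
rational coefficients in a basis of cocharacters of $X_k$. Its kernel
is therefore spanned by differentials of monomials. By (\ref{tower}),
Lemma \ref{limit} applies to $X_{k-1}$ and $X_{k-1}\times\C$ for every
$k$.

Start with $F_m$. For $k=m,\dots,p+1$, let $F_{k-1}$ be the field
generated by $\overline{F_k}$ and the Casimir functions of $X_{k-1}$.
By Proposition \ref{complete} and Lemma \ref{limit}, all these fields
are complete. The coefficients of $\chi_j(\Phi_k)$ are polynomial in
$t_k$, and at $t_k=0$ they become the coefficients of
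$\chi_j(\Phi_{k-1})$. So each $F_k$ contains the coefficients of
$\chi_j(\Phi_k)$. For $k=p$ the loops are constant, and $\Phi_p$
identifies $X_p$ with a Poisson open subset $U\subset G^{u,v}$. Thus
$F_p$ is a complete subfield of $\C(U)$ containing
$\chi_1,\dots,\chi_n$.

It remains to pass to the given leaf, on which some elements of $F_p$
may have poles or become dependent. In suitable monomial coordinates
$U=T\times(\C^\times)^e$, where $T$ is a symplectic torus and the
coordinates $c_1,\dots,c_e$ on the second factor are Casimir
functions. By Lemma \ref{meets}, $S\cap U$ is nonempty. It is the
complement of a proper subvariety in $S$, so it is connected and is a
leaf of $U$. Hence it is given by equations $c_i=c_i^0$. Apply Lemma
\ref{limit} with $\xi=0$ and $t=c_i-c_i^0$, for $i=e,\dots,1$ in turn.
The result is a complete subfield of $\C(S\cap U)=\C(S)$. It contains
the functions $\chi_j|_S$, because the $\chi_j$ are regular on $U$.
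\eb

\begin{rem}\rm
For $SL_N$, the term linear in $t$ in the characteristic polynomial of
$g\exp(te_0^+)$ is, up to a simple factor, the minor of $g-\mu$
obtained by deleting the last row and the first column. So the first
chop polynomial of \cite{DLNT} appears as a first order term of
spectral invariants.
\end{rem}

\subsection{The hypotheses cannot be removed}

Let $G=SL_3$ with the trace form, and let
$\sigma=\kappa\,\alpha_1\wedge\alpha_2$, where $\alpha_1,\alpha_2$ are
the simple roots. Take $u=s_2s_1$ and $v=s_1s_2$. The cell $G^{u,v}$
has dimension six.

\begin{proposition}\label{sharp}
For $\kappa=0$, and for all but finitely many other $\kappa\in\C$, a
Zariski open subset of $G^{u,v}$ lies in a single symplectic leaf $S$.
Consider the Hamiltonian $\tr g$ on $S$.
\begin{enumerate}
\item If $\kappa=0$, it has at most two independent integrals which
are restrictions of regular functions on $G$.
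\item If $\kappa\notin\Q$, it has at most two independent rational
integrals.
\end{enumerate}
\end{proposition}

Either kind of integrability on $S$ requires at least three
independent integrals. So the rational functions in Theorems \ref{deg}
and \ref{main} cannot be replaced by regular functions on $G$, and
both theorems fail for irrational twists. Part 1 is a version, for one
leaf, of the theorem of M\'esz\'aros \cite{Me} on the Poisson
centralizer of the trace.

\medskip
\pf Use the coordinates given by the sequence
$e_1^+,e_2^+,e_2^-,e_1^-$. For a monomial $t^a$ in $t_1,\dots,t_4$ and
a function $f_0$ on $H$, formula (\ref{tower}) gives
$\{f_0,t^a\}=t^a\,\partial_{\eta(a)}f_0$, where
\[
\eta(a)=\sum_k a_k\eta_k
=\tfrac12\big((a_1+a_4)\alpha_1+(a_2+a_3)\alpha_2\big)
+\sigma\big((a_1-a_4)\alpha_1+(a_2-a_3)\alpha_2\big).
\]
If $\kappa=0$, the kernel of $a\mapsto\eta(a)$ is spanned by the
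exponents of $t_1/t_4$ and $t_2/t_3$, and (\ref{tower}) gives
$\{t_1/t_4,\,t_2/t_3\}=t_1t_2/(t_3t_4)$. So $\pi_4$ is nondegenerate
for $\kappa=0$, and hence for all but finitely many $\kappa$.

Expand rational functions in iterated Laurent series in
$t_1,\dots,t_4$ with coefficients in $\C(H)$. The bracket respects the
multidegree in $t$, and the lowest term of $\tr g$ is $\tr h$. If a
nonzero integral $f$ has lowest term $f_0(h)t^a$, then
$\{\tr h,f_0t^a\}=0$. This means that $\tr(\eta(a)h)=0$ for all
$h\in H$, so $\eta(a)=0$.

In case 1 the exponents $a_k$ are nonnegative, so $a=0$. In case 2 the
two terms of $\eta(a)$ must vanish separately, and again $a=0$. In
both cases $f\mapsto f_0$ is an injective homomorphism from the
algebra of integrals in question to $\C(H)$, which has transcendence
degree two. \eb

\section{Toda flows on coadjoint orbits}

\subsection{From generic orbits to all orbits}

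\begin{proposition}\label{solv}
Let $\Sigma$ be a connected solvable linear algebraic group with Lie
algebra $\s$. Suppose that a set $A$ of polynomials on $\s^*$ lies in
a complete subfield $F\subset\C(\s^*)$. Then $A$ is Liouville
integrable on every coadjoint orbit $\Or$.
\end{proposition}

\pf 1. The field $\C(\Or)$ has some complete subfield. Indeed, let
$x\in\Or$ and let $\mathfrak p$ be the Vergne polarization at $x$
defined by a complete flag of ideals of $\s$ \cite[\S1.12]{Dix}. It is
a subalgebra, it is maximal isotropic for the form $x([\ ,\ ])$, and
it is normalized by the stabilizer $\Sigma_x$. Its algebraic hull has
the same derived algebra, so the hull is isotropic too and equals
$\mathfrak p$. Thus $\mathfrak p$ is the Lie algebra of an algebraic
subgroup $\Sigma'\supset\Sigma_x$. The fibers of
$\Or=\Sigma/\Sigma_x\to\Sigma/\Sigma'$ are Lagrangian, so
$\C(\Sigma/\Sigma')$ is complete.

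2. Write points of $T^*\Sigma=\Sigma\times\s^*$ as $(b,y)$, using left
translations. Choose the sign of the bracket so that $y$ is a Poisson
map. The maps $y$ and $\Ad_b^*y$ are the moment maps of the two
commuting actions of $\Sigma$. The functions $f(y)$ and
$f(\Ad_b^*y)$, $f\in F$, therefore commute. At a general point the
images of the codifferentials of the two moment maps intersect in a
space of dimension $i=\dim\s-\rk\pi_{\s^*}$. So these functions
generate a field of transcendence degree at least
$2b(\s^*)-i=\dim\s$, and this field is complete.

3. The map
\[
(x,b,y)\mapsto(\Ad_b^*x,\ b,\ x+y)
\]
is a Poisson automorphism of $\Or\times T^*\Sigma$. Indeed, the
components of $\Ad_b^*x$ have the same brackets as those of $x$, they
commute with $b$ and with $x+y$, and the pair $(b,x+y)$ has the same
brackets as $(b,y)$. This is the classical form of Fell's absorption
principle. Pulling back the compositum of the fields from steps 1 and
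2, we obtain a complete subfield of $\C(\Or\times T^*\Sigma)$ which
contains $f(x+y)$ for all $f\in A$.

4. Write $b$ as the product of a unipotent element and an element of a
fixed maximal torus. Let $q_1,\dots,q_N$ be multiplicative coordinates
on the torus, followed by exponential coordinates on the unipotent
radical adapted to a decreasing flag of ideals of $\s$. Put
$D_j=q_j\partial_{q_j}$ for the coordinates of the first kind and
$D_j=\partial_{q_j}$ for the others. Every left invariant vector field
has the triangular form $\sum_jc_j(q_1,\dots,q_{j-1})D_j$. Let $p_j$
be the symbol of $q_j\partial_{q_j}$ and let $t_j=1/q_j$. In these
birational coordinates the Poisson structure of $T^*\Sigma$ is
$-\sum_j\partial_{p_j}\wedge t_j\partial_{t_j}$, and each component of
$y$ has the form
\[
\sum_j c_j(q_1,\dots,q_{j-1})\,y_j,\qquad
y_j=p_j\ \mbox{ or }\ y_j=p_jt_j .
\]
For $j=N,\dots,1$ apply Lemma \ref{limit} twice: first with $t=t_j$
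and $\xi=-\partial_{p_j}$, then with $t=p_j$ and $\xi=0$. At stage $j$
the summands with larger index are already absent. So $f(x+y)$ is
polynomial in $t_j$ and $p_j$, and the two limits delete the $j$-th
summand. At the end we have a complete subfield of $\C(\Or)$
containing $f(x)$ for all $f\in A$. \eb

\subsection{Integrability on an arbitrary orbit}

Let $\epsilon=e_1^++\dots+e_n^+$, and identify $\bo_+^*$ with
$\epsilon+\bo_-$. The Kostant--Toda Hamiltonians are the restrictions
of the basic invariant polynomials $I_1,\dots,I_n$ of $\g$. We use the
following facts \cite{Ko63,Ko78,Ve}. The non-regular elements have
codimension three in $\g$. At a regular element the gradients
$\nabla I_j$ form a basis of the centralizer. All elements of
$\epsilon+\bo_-$ are regular, and the map
$(I_1,\dots,I_n):\epsilon+\bo_-\to\C^n$ is a submersion whose fibers
are $N^-$-orbits.

\begin{theorem}\label{toda}
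For every complex simple Lie algebra $\g$, the Kostant--Toda
Hamiltonians are Liouville integrable on every coadjoint orbit of
$B^+$.
\end{theorem}

\pf Let $\s=\hb_+/z\hn_+$. It is the Lie algebra of the solvable group
$B^+\ltimes(\g/\n_+)$. Identify $\s^*$ with the space of loops
\[
\gamma=\epsilon+x+z^{-1}y,\qquad x\in\bo_-,\quad y\in\bo_+ .
\]
The coadjoint orbits contained in $\{y=0\}$ are those of $B^+$. By
Proposition \ref{solv} it is enough to show that the coefficients of
the polynomials $I_j(\gamma(z))$ generate a complete subfield
$F\subset\C(\s^*)$.

We follow the proof of Proposition \ref{complete}. The tangent space
is $V=\bo_-+z^{-1}\bo_+$, and $dF$ consists of the restrictions of the
series $\phi=\sum_jc_j(z)\nabla I_j(\gamma)$. Let $P'$ be the
projection onto $\hb_+$ along $\hn_-$. Up to sign, the Hamiltonian
vector of $\phi$ is the projection of $[P'\phi,\gamma]$ to $\hb_-$
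along $\hn_+$. Since $[\phi,\gamma]=0$, the element
$[P'\phi,\gamma]=[(P'-1)\phi,\gamma]$ already lies in $\hb_-$. It is
orthogonal to all $\nabla I_j(\gamma)$, so $\pi(dF)\subset\ker dF$.

For fixed $z\in\C^\times$ the affine map $(x,y)\mapsto\gamma(z)$ is
onto $\g$. So for general $(x,y)$ the element $\gamma(z)$ is regular
for all $z\ne0$, including $z=\infty$, and $y$ is regular semisimple.
Let $a\in\ker dF$. The map $\ad\gamma(z)$ has constant rank on the
affine line $z\ne0$, so $a=[\zeta,\gamma]$ with
$\zeta\in\g[z^{-1}]$. The vector $a(\infty)$ is tangent to the
$N^-$-orbit of $\epsilon+x$. After subtracting from $\zeta$ a constant
linear combination of the $\nabla I_j(\gamma)$, we may therefore
assume that $\zeta\in\hn_-$.

The series $z\gamma=y+O(z)$ is $\B_+$-conjugate to an element of
$\h[[z]]$ with regular constant term. This element acts on each root
space by a unit of $\C[[z]]$. Since $[\zeta,z\gamma]=za\in\hb_+$, we
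conclude that $\zeta=\nu+\phi$, where $\nu\in\hn_+$ and
$\phi\in\g((z))$ commutes with $\gamma$. Then $\phi$ represents an
element of $dF$, and $P'\phi=-\nu$. So
$a=[\nu,\gamma]=-[P'\phi,\gamma]\in\pi(dF)$. \eb

\section{Conclusion}

For the standard structure, the degenerate integrability established
in \cite{R} can be strengthened to Liouville integrability on every
leaf and in every type. The commuting integrals are rational, and they
are limits of spectral invariants of loops. Degenerate integrability
itself holds on every leaf of every factorizable group with algebraic
dual.

We have not proved Liouville integrability for structures with a
nontrivial Belavin--Drinfeld triple. For these structures the dual
group is not solvable, and we do not know a chain of Poisson divisors
leading from a large cell of the loop group to a given leaf. We also
do not know whether the integrals in Theorem \ref{main} can always be
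chosen regular on the leaf itself. Proposition \ref{sharp} only shows
that they need not extend to the group.

\section{Appendix. Proof of Lemma \ref{local}}

We treat the sign $+$. The other case is obtained by exchanging $z$
with $z^{-1}$ and $B^+$ with $B^-$. The statement is invariant under
conjugation by $\B_+$. We first show that $\gamma$ is
$\B_+$-conjugate to $hz^\lambda$ with $h\in H(\C[[z]])$. This is a
standard property of regular translations.

Let $U'$ and $U''$ be the intersections of $\B_+$ with the unipotent
subgroups of $G(\C((z)))$ whose roots are positive, respectively
negative, on $\lambda$. We have the Iwahori factorization
$\B_+=U'\,H(\C[[z]])\,U''$. Say that an element has level $k$ if it is
congruent to $1$ modulo $z^k$. Conjugation by $z^\lambda$ preserves
$U'$ and raises levels in it. Conjugation by $z^{-\lambda}$ does the
same for $U''$.

After conjugating, we may assume that $\gamma\in\B_+z^\lambda$. Write
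\[
\gamma=a\,h\,b\,z^\lambda=a\,h\,z^\lambda b_1,\qquad
a\in U',\quad b,b_1\in U''.
\]
If $b$ has level $k$, then $b_1$ has level $k+1$. Conjugation by $b_1$
turns $\gamma$ into $b_1ah\,z^\lambda=a'h'b'z^\lambda$. Here $b'$ has
level $k+1$, because the factorization is unique modulo $z^{k+1}$.
Repeat this step. The conjugating elements tend to $1$, so their
product converges, and in the limit $\gamma=ahz^\lambda$. Now
conjugation by $a^{-1}$ gives $hz^\lambda a=a_1hz^\lambda$, where
$a_1\in U'$ has higher level than $a$. Repeating this step as well, we
reach $\gamma=hz^\lambda$.

For such $\gamma$ the operator $\Ad_\gamma$ is the identity on
$\h((z))$. On the root space $\g_\alpha((z))$ it is multiplication by
a series $q_\alpha$ of order $(\alpha,\lambda)\ne0$. Therefore
\[
\C[[z]]+q_\alpha\C[[z]]=(1-q_\alpha)\,\C[[z]].
\]
Put $M_\alpha=\hb_+\cap\g_\alpha((z))$. It is a $\C[[z]]$-module
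contained in $\hn_+$. The hypothesis says that the $\alpha$-component
of $\zeta$ satisfies
\[
(1-q_\alpha)\zeta_\alpha\in M_\alpha+q_\alpha M_\alpha
=(1-q_\alpha)M_\alpha ,
\]
so $\zeta_\alpha\in M_\alpha$. We take $\nu=\sum_\alpha\zeta_\alpha$,
and let $\phi$ be the component of $\zeta$ in $\h((z))$. \eb

\end{document}
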